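# Slow decorrelation and sharp variance asymptotics for the domino shuffling growth process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chhita and Toninelli proved that, in the rough phase, the height fluctuations of the domino shuffling process grow at most logarithmically in time. We prove that the variance is $\pi^{-2}\log t+O(\log\log t)$ in every space-time direction except the characteristic one. Along the characteristic the leading constant is at most half as large, and fluctuations on scale $R$ are transported rigidly up to time $R^2/(\log R)^C$. These results hold for arbitrary periodic weights. For uniform weights we prove the matching lower bound on the characteristic, outside a set of times of density zero.

## 1. Introduction

### 1.1 The model

We use the height conventions of [CT21]. Index the faces of the square lattice by $\mathbb Z^2$, with unit vectors $\mathbf e_1,\mathbf e_2$. The height function of a dimer cover changes by $1_e-\frac14$ when an edge $e$ is crossed with its white endpoint on the right.

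In the step $t\to t+1$, the shuffling algorithm deletes, slides and creates dimers around the faces $z$ with $z_1+z_2\equiv t \pmod 2$. It then exchanges the two colours. The heights of the other faces do not change. Checking the three cases gives, independently at the updated faces (compare [Zh]),

$$h_{t+1}(z)=\begin{cases}\max_\pm h_t(z\pm \mathbf e_2)-\frac14&\text{with probability }p_t(z),\\ \min_\pm h_t(z\pm \mathbf e_1)+\frac14&\text{otherwise.}\end{cases}\tag{1.1}$$

The two values coincide unless dimers are created. The probabilities $p_t(z)$ are determined by the edge weights, which evolve deterministically by spider moves.

The process starts from the ergodic Gibbs measure of slope $\rho$, where $|\rho_1|+|\rho_2|<\frac12$. At time $t$ its law is the Gibbs measure of the same slope for the time-$t$ weights [CT21, §2.2]. We assume one of the following.

* **(Per)** The weights are positive and periodic under $\Lambda=(2n\mathbb Z)^2$, and $2n\rho\notin\mathbb Z^2$.
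* **(Uni)** All weights are equal, and $\Lambda=\{z:z_1+z_2\text{ even}\}$.

These cases cover every rough slope of the two-periodic model of [CT19], for every $a\le1$. They also cover every rough slope for generic periodic weights.

### 1.2 Previous results

For two-periodic weights, [CT19, Theorem 3.8] shows that the centred height increment over time $k$, divided by $\sqrt{\log k}$, is tight. The logarithmic upper bound was extended to all periodic weights in [CT21]. To my knowledge this is the best previous fluctuation result for the process. That paper also proves that the speed $v(\rho)$ exists and is smooth at rough slopes, and that $c:=-\nabla v(\rho)$ satisfies $|c_1|+|c_2|<1$. Logarithmic upper bounds for other driven dimer models are in [CFT].

Borodin and Ferrari [BF] obtained Gaussian free field fluctuations for a related process with packed initial data, but only along space-like paths. They conjectured an extension to time-like directions, with slow decorrelation along characteristics; see [BF, Conjecture 1.4] and [To, §2.2.2]. Slow decorrelation was proved for Gaussian limits of such models in [BCT, BCF].

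For the regularised anisotropic KPZ equation, [CET] proves logarithmic superdiffusivity. The recent paper [CGT] studies the diffusivity of a dynamics on the bead model. Both concern processes different from (1.1).

### 1.3 New results

Define the characteristic by
$$c_t=-\nabla_\rho\,\mathbb E[h_t(0)-h_0(0)].$$
We shall see that $c_t/t\to c$. Fix a smooth compactly supported probability density $\theta$ on $\mathbb R^2$ and put $\theta_R=R^{-2}\theta(\cdot/R)$. Regarding $h_t$ as constant on each face, set
$$h_t^R(y)=\int\theta_R(x-y)h_t(x)\,dx,\qquad V_t(z)=\operatorname{Var}\big(h_t(z)-h_0(0)\big).$$

**Theorem 1.** There is a constant $C$, depending on the weights, $\rho$ and $\theta$, such that the following hold for $t\ge3$.

1. For all $R\ge1$ and $y\in\mathbb R^2$,
$$\operatorname{Var}\big(h_t^R(y+c_t)-h_0^R(y)\big)\le C\,\frac t{R^2}\,\log^C(t+R).$$
2. For all $|z|\le t^2$,
$$V_t(z)\le\frac1{\pi^2}\log\big(|z-c_t|+\sqrt t\big)+C\log\log t.$$
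If moreover $|z-c_t|\ge C\sqrt t\log^Ct$, then
$$\Big|V_t(z)-\frac1{\pi^2}\log\big(|z-c_t|+\sqrt t\big)\Big|\le C\log\log t.\tag{1.2}$$
3. In case (Uni), (1.2) holds for all $|z|\le t^2$, except for a set of times having $O(N/\log N)$ elements in $[1,N]$.

The same proof applies with any fixed face in place of $0$.

**Corollary 2.** For every velocity $\beta\ne c$,
$$V_t(\lfloor\beta t\rfloor)=\pi^{-2}\log t+O(\log\log t).$$
In particular, in the notation of [CT19], for all $0<a\le1$ and all slopes in $\mathcal L$,
$$\operatorname{Var}\big(h_k(f)-h_0(f)\big)=\pi^{-2}\log k+O(\log\log k).$$

Indeed, one step in [CT19] consists of two shuffles and a diagonal shift. This corresponds to $\beta=(\frac12,\frac12)$, which differs from $c$ because $|c_1|+|c_2|<1$.

I do not prove the lower bound near the characteristic for non-uniform weights, and I do not remove the exceptional times in part 3.

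The main tool is a static Boltzmann–Gibbs estimate against *increasing* functions (Proposition 9). It applies to the dynamics because (1.1) is monotone. Its proof combines Kasteleyn estimates with the FKG inequality and Eldan's stochastic localization [El].

## 2. Preliminaries

Sections 2–4 concern a single time, which we omit. Write $\mu$ for the Gibbs measure and $\bar h=h-\mathbb Eh$. We identify $\Lambda$ with $\mathbb Z^2$ through a basis $\gamma_1,\gamma_2$, and use the corresponding coordinates on $\mathbb R^2$.

### Kasteleyn theory

Absorb the magnetic field into the weights $\mathrm{wt}(e)$. Let $K(w,b)$ be a real periodic Kasteleyn matrix, $\hat K(k)$ its Fourier transform, and $P=\det\hat K$. We use the following standard facts [KOS].

* **(K1)** Let $K^{-1}$ be the inverse Fourier transform of $\hat K^{-1}$. Distinct edges $e_i=b_iw_i$ are all present with probability $\prod_i K(e_i)\det K^{-1}(b_i,w_j)$. Each edge has positive probability. Along a sequence of tori, the dimer measures converge to $\mu$, and the inverses of the four Kasteleyn matrices converge entrywise to $K^{-1}$.
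* **(K2)** $P$ has exactly two zeros $\pm k_0$ on the torus. They are distinct, and $dP(k_0):\mathbb R^2\to\mathbb C$ is invertible.
* **(K3)** There are nonzero solutions of $K\phi=0$ and $\psi K=0$ with $\phi(b+x)=e^{ik_0x}\phi(b)$ and $\psi(w+x)=e^{-ik_0x}\psi(w)$. There is also a real-linear isomorphism $\zeta:\mathbb R^2\to\mathbb C$ such that, for bounded $b,w$,
$$K^{-1}(b+x,w+y)=2\operatorname{Re}\frac{\phi(b+x)\psi(w+y)}{\zeta(x-y)}+O(|x-y|^{-2}).$$
* **(K4)** $\operatorname{Var}(h(x)-h(0))\sim\pi^{-2}\log|x|$. For the constant see [CT21, §2.2].

All constants can be taken uniform in time. Indeed, shuffling changes $P$ only by a constant factor [GK; CT21, §2.2], so we may normalise $P$ to be fixed. Matchings of $\mathbb Z^2/\Lambda$ in one homology class contribute to $P$ with one sign, so all matchings have bounded weight. Each of the four brickwork matchings is alone in its class, so its weight is bounded below. Their average lies in the relative interior of the matching polytope. The log-weight, being linear, is therefore bounded on that polytope. Thus the weights stay in a compact set modulo gauge.

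### Conventions

Let $L$ be large and $\lambda=\log L$. We write $F\lesssim G$ if $|F|\le\lambda^CG$ for a constant $C$. A quantity is *negligible* if it is $O(e^{-\delta\lambda^2})$ for a constant $\delta>0$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

All regions have diameter at most $L^3$, so union bounds over sites are harmless. If a variable is bounded by $L^C$, a w.o.p. bound on it passes to its conditional expectations, up to a negligible error.

A *linear statistic* is a finite sum $X=\sum_e\alpha_e(1_e-\mu(e))$.

**Lemma 3.** We have $X\lesssim\|\alpha\|_2$ and $\bar h(z)-\bar h(z')\lesssim1$, both w.o.p. and in $L^2$. Consequently,
$$\Big\|\sum_zG(z)\bar h(z)\Big\|_{L^2}\lesssim\|G\|_1\qquad\text{whenever }\sum_z G(z)=0.\tag{2.1}$$

*Proof.* Take $\alpha$ real with $\|\alpha\|_2=1$, and put $d_e=e^{\pm\alpha_e}-1$. By (K1) and (K3),
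$$\mathbb E e^{\pm\sum\alpha_e1_e}=\det(1+M),\qquad |M_{ee'}|\le \frac{C|d_ed_{e'}|^{1/2}}{1+\operatorname{dist}(e,e')},$$
with $\operatorname{tr}M=\sum d_e\mu(e)$. The inequality $|\det(1+M)|\le\exp(\operatorname{Re}\operatorname{tr}M+\frac12\|M\|_{HS}^2)$ gives $\mathbb Ee^{\pm X}\le e^{C\lambda}$. This proves the first claim. Averaging over dual paths writes $\bar h(z)-\bar h(z')$ as a linear statistic with $\|\alpha\|_2^2\le C\lambda$, because effective resistances in $\mathbb Z^2$ are logarithmic. ∎

### Symbols

A *local observable* is a linear statistic whose support and coefficients are bounded by constants. Let $X_x$ be its translate by $x\in\Lambda$. Its *symbol* is
$$[X]=\sum_e\alpha_eK(e)\phi(b_e)\psi(w_e).$$
A real local observable is *neutral* if $[X]=0$.

The flow $K(e)\phi(b_e)\psi(w_e)$ is periodic and divergence-free. Hence $\omega(x)=[\bar h(z+x)-\bar h(z)]$ is linear in $x$ and independent of $z$. Put $X^j=\bar h(\gamma_j)-\bar h(0)$ and $\omega_j=[X^j]$.

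By Jacobi's formula, $(\omega_1,\omega_2)$ is a nonzero multiple of $(\partial_2P,-\partial_1P)(k_0)$. So $\omega$ extends to an isomorphism $\mathbb R^2\to\mathbb C$. Let $A(k)=\sum A_{ij}k_ik_j$ be the positive multiple of $|\omega_2k_1-\omega_1k_2|^2$ with determinant one. It does not depend on time.

**Lemma 4.** If $X$ is a real local observable and $[X]=\omega(a)$, then its mean at slope $\rho'$ is $a\cdot(\rho'-\rho)+O(|\rho'-\rho|^2)$.

*Proof.* Nearby slopes correspond to small magnetic fields $B$, which replace $k$ by $k-iB$ in the integral for $K^{-1}$. By (K2), the cylinder $\{k-isB:0\le s\le1\}$ meets $\{P=0\}$ transversally, in two conjugate arcs of length comparable to $|B|$.

By the residue theorem, the change in $\mu(e)$ is an integral over these arcs. There the adjugate of $\hat K$ is, up to $O(|B|)$, a fixed multiple of $\phi\psi^T$ or its conjugate. The change is therefore
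$$\operatorname{Re}\big(\beta K(e)\phi(b_e)\psi(w_e)\big)+O(|B|^2),$$
where $\beta$ is independent of $e$ and $|\beta|\asymp|B|$. Apply this to $X$, $X^1$ and $X^2$. ∎

Summing over time steps, the mean of $h_t(0)-h_0(0)$ changes by $-c_t\cdot(\rho'-\rho)+O(t|\rho'-\rho|^2)$ when $\rho$ is replaced by $\rho'$. Hence $c_t/t\to c$.

Finally, choose $\gamma\in\Lambda$ with $e^{2ik_0\gamma}\ne1$ and define a finitely supported function $\Phi$ by
$$\hat\Phi(k)=\Big(\frac{\cos k\gamma-\cos2k_0\gamma}{1-\cos2k_0\gamma}\Big)^2.$$
The *filtered* observable $\tilde X=\sum_y\Phi(y)X_y$ has the same symbol as $X$. Let $\mathsf L$ be the filtered version of the discrete Laplacian $-\sum A_{ij}(X^j_{\gamma_i}-X^j_0)$. Write $\mathsf L(f)=\sum_xf(x)\mathsf L_x$.

## 3. Conditional expectations in a box

Let $Q_\ell(x)$ be the square of faces of half-side $\ell$ centred at $x$. Let $\mathcal F_{x,\ell}$ be generated by the height differences outside it.

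**Proposition 5.** Let $1\le\ell\le2L$ and $\mathcal F=\mathcal F_{x,\ell}$. The following hold w.o.p.

* **(a)** $\mathbb E[\tilde X_x\mid\mathcal F]\lesssim\ell^{-2}$ for neutral $X$.
* **(b)** $\mathbb E[\mathsf L_x\mid\mathcal F]\lesssim\ell^{-3}$.
* **(c)** $\operatorname{Cov}(1_e,1_{e'}\mid\mathcal F)-\operatorname{Cov}(1_e,1_{e'})\lesssim d/\ell$ for edges within distance $d\ge1$ of $x$.

*Proof.* Centre the box at $0$ and put $\varepsilon=1/\ell$. We may assume that $\ell$ exceeds a large power of $\lambda$, since otherwise the claims are trivial.

In this proof, a *polynomial* has degree $\lesssim1$, and $\|p\|$ is its supremum on the box under discussion. We use two facts.

* **(P1)** By the Markov brothers' inequality, a derivative of $p$ along a side of length $\ell'$ is $\lesssim\|p\|/\ell'$. So there is a sub-box, with sides $\gtrsim$ those of the box, on which $p$ is within $\|p\|/10$ of a constant of modulus $\|p\|$.
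* **(P2)** For fixed distinct lattice characters $\chi_j$, linear independence gives
$$\max_j|p_j(x)|\le C\max_{|x'-x|\le C}\Big|\sum_j\chi_j(x')p_j(x')\Big|+C\max_j\|\nabla p_j\|.$$

Given $\mathcal F$, the configuration inside is a dimer model on a graph $G$, namely the square with some boundary vertices removed. The restriction $K_G$ is a Kasteleyn matrix for $G$. We study $r=K_G^{-1}-K^{-1}$.

**Step 1: a crude bound.** For a finite bipartite graph, let $m(b,w)$ be the partition function with $b,w$ removed, divided by the full partition function. If $b'w$ is an edge, then
$$\mathrm{wt}(b'w)\,m(b,w)\,m(b',w')\le m(b,w').\tag{3.1}$$

This is a switching argument of the type used in [KRS]. It is trivial if $b=b'$ or $w=w'$. Otherwise, superimpose the two matchings counted on the left and add the edge $b'w$. The result consists of cycles, doubled edges, and an odd path from $b$ to $w'$. It splits into a perfect matching and a matching missing $b,w'$. On both sides the number of splittings is $2^{\#\text{cycles}}$, and adding the edge destroys no cycle. This proves (3.1).

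Where edge probabilities are bounded below, (3.1) shows that moving $b$ or $w$ a bounded distance changes $m(b,w)$ by a bounded factor. Fix an edge $b_0w_0$ and write $m(x,y)=m(b_0+x,w_0+y)$. In such a region we then have
$$m(x,y)\,m(y,y')\le C\,m(x,y'),\qquad m(x,x)\le C.\tag{3.2}$$

On a torus $T$, one of the four Kasteleyn determinants is at least half the partition function in modulus. Cofactors are bounded by the partition functions with two vertices removed. So (K1) gives $\liminf m_T(b,w)\ge\frac12|K^{-1}(b,w)|$. By (K3), after a bounded move of $b$ and $w$,
$$\liminf m_T(y,x)\ge \frac1{C(1+|x-y|)}.$$
Now (3.2) yields $\limsup m_T(x,y)\le C(1+|x-y|)$.

Decomposing according to the configuration outside the box gives $\mathbb E_T\,m_G(b,w)\le m_T(b,w)$ for interior $b,w$. Hence $\mathbb E\,m_G(b,w)\le C\ell$. Since $|K_G^{-1}|\le m_G$, w.o.p.
$$m_G(b,w)\le e^{\lambda^2},\qquad |r(b,w)|\le e^{\lambda^2}\qquad\text{for all interior }b,w.\tag{3.3}$$

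**Step 2: polynomial approximation.** Set $r=0$ away from interior vertices. Away from the boundary we have $Kr=0$ and $rK=0$.

A rescaled Chebyshev polynomial $q$, of degree a small multiple of $\ell$, satisfies $q(0)=1$, $|q|\le1$ on $[0,\|K\|^2]$, and $|q|\le e^{-\lambda^3}$ on $[\lambda^8\ell^{-2},\|K\|^2]$. In $Q_{\ell/2}\times Q_{\ell/2}$,
$$r=q(K^TK)\,r\,q(KK^T).$$

By (K2) and (3.3), only frequencies within $C\lambda^4/\ell$ of $\pm k_0$ contribute non-negligibly to the right side. Expand the remaining exponentials to order $\lambda^5$. For $b,w$ in a fundamental domain and $x,y$ in a central square $\mathcal C$ of side comparable to $\ell$, we obtain
$$\begin{gathered}r=\sum_{\sigma,\tau=\pm}r_{\sigma\tau}+\text{negligible},\\ r_{\sigma\tau}(b+x,w+y)=e^{ik_0(\sigma x-\tau y)}p_{\sigma\tau}(x,y)_{bw}.\end{gathered}\tag{3.4}$$
The $p_{\sigma\tau}$ are matrix-valued polynomials with $p_{-\sigma,-\tau}=\overline{p_{\sigma\tau}}$.

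**Step 3: edge probabilities.** For $e=bw$,
$$\mathbb E[1_{e+x}\mid\mathcal F]-\mu(e)=K(e)\,r(b+x,w+x).$$
Up to a negligible error, this is a combination of the distinct characters among $1,e^{\pm2ik_0x}$, with polynomial coefficients. Let $M$ be the largest norm of these coefficients.

By (P1), the average of the left side against some character, over some square of side $\gtrsim\ell$, has modulus at least $M/2$, up to a negligible error. By Lemma 3, all such averages are $\lesssim\varepsilon$ w.o.p. Thus $M\lesssim\varepsilon$. In particular, conditional edge probabilities in $\mathcal C$ are bounded below, and (3.2) holds there for $m_G$.

**Step 4: boundedness near the diagonal.** Let $\ell'=\ell/\lambda^{C'}$ with $C'$ large. Now let $M$ be the maximum of $|p_{\sigma\tau}(x,x+v)|$ over $\sigma,\tau$, $x\in\frac12\mathcal C$ and $|v|_\infty\le\ell'$.

By (P1), there is a lattice progression $x_j=x_0+jv$, $0\le j\le n=\lceil\lambda^2\rceil$, along which $|p_{\sigma\tau}(x_j,x_{j+1})|\ge M/2$ for some $\sigma,\tau$. By (P2) and $|K_G^{-1}|\le m_G$,
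$$m_G(x_j,x_{j+1})\ge M/C-C.$$
Multiplying these inequalities by means of (3.2) contradicts (3.3) unless $M\le C$.

From now on, restrict $x,y$ to a central square of side comparable to $\ell'\gtrsim\ell$. There $p_{\sigma\tau}=O(1)$, and its $j$-th derivatives are $\lesssim\varepsilon^j$.

**Step 5: scalar amplitudes.** By (P1) and (P2), each $Kr_{\sigma\tau}$ and each $r_{\sigma\tau}K$ is negligible. Taylor expansion gives
$$|\hat K(\sigma k_0)p_{\sigma\tau}|+|p_{\sigma\tau}\hat K(\tau k_0)|\lesssim|\nabla p_{\sigma\tau}|+\varepsilon^2.$$

On $\phi,\psi,\zeta$, let the subscript $+$ do nothing and the subscript $-$ denote conjugation. Decompose orthogonally
$$p_{\sigma\tau}=a_{\sigma\tau}\phi_\sigma\psi_\tau^T+p'_{\sigma\tau}.$$
Since $\hat K(\pm k_0)$ has corank one, $p'_{\sigma\tau}\lesssim\varepsilon$. Hence $\nabla p'_{\sigma\tau}\lesssim\varepsilon^2$, and the same inequality now gives
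$$p'_{\sigma\tau}\lesssim|\nabla a_{\sigma\tau}|+\varepsilon^2.\tag{3.5}$$

Put $a^\circ(x)=a_{++}(x,x)$. Step 3, applied to $X^1$ and $X^2$, gives $\operatorname{Re}(\omega_ja^\circ)\lesssim\varepsilon$ for $j=1,2$. Therefore
$$a^\circ\lesssim\varepsilon,\qquad\nabla a^\circ\lesssim\varepsilon^2.\tag{3.6}$$

**Step 6: the two-point function.** Let $X,Y$ be complex linear combinations of $X^1,X^2$, with edge coefficients $\alpha,\alpha'$. Let $[X]_\sigma$ be the symbol formed with $\phi_\sigma,\psi_\sigma$. The pair $([X]_+,[X]_-)$ can be prescribed freely. For disjoint supports,
$$\begin{aligned}\operatorname{Cov}(X_x,Y_y\mid\mathcal F)=-\sum_{e,e'}&\alpha_e\alpha'_{e'}K(e)K(e')\\&\times K_G^{-1}(b_e+x,w_{e'}+y)\,K_G^{-1}(b_{e'}+y,w_e+x).\end{aligned}$$

Insert (K3) and (3.4). Since $r=O(1)$, we get for all $x,y$ in our square
$$|\zeta(x-y)|^2\operatorname{Cov}(X_x,Y_y\mid\mathcal F)=\Pi(x,y)+\text{oscillating terms}+O(1).\tag{3.7}$$
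The oscillating terms are nontrivial characters times polynomials of size $O(\ell^2)$. The non-oscillating polynomial is
$$\begin{aligned}\Pi(x,y)={}&\sum_\sigma\zeta_{-\sigma}(x-y)\Big\{[X]_\sigma[Y]_\sigma\big(a_{\sigma\sigma}(x,y)-a_{\sigma\sigma}(y,x)\big)+E_\sigma(x,y)\Big\}\\&-|\zeta(x-y)|^2N(x,y).\end{aligned}$$
Here $E_\sigma$ and $N$ are polynomials, and $E_\sigma\lesssim\varepsilon$. With $a_*=\max_{\sigma,\tau}|a_{\sigma\tau}(x,x)|$, they satisfy
$$N(x,x)-\sum_{\sigma,\tau}[X]_\sigma[Y]_\tau\,a_{\sigma\tau}(x,x)a_{\tau\sigma}(x,x)\lesssim\varepsilon a_*+\varepsilon^2.$$

Average (3.7) against any smooth bump in $(x,y)$ of mass one and width $\gtrsim\ell$. On the left, sum by parts once in each variable. Conditional height covariances are $\lesssim1$ by Lemma 3, so the average is $\lesssim1$. Two summations by parts give the same bound for the oscillating terms. By (P1), $\Pi\lesssim1$, and so $\nabla^2\Pi\lesssim\varepsilon^2$.

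Consider the term of $\Pi(x+v/2,x-v/2)$ that is quadratic in $v$. For unit $v$, it gives the following bound on the diagonal:
$$\begin{aligned}&\sum_\sigma[X]_\sigma[Y]_\sigma\,\zeta_{-\sigma}(v)\,v\cdot(\nabla_x-\nabla_y)a_{\sigma\sigma}\\&\qquad-|\zeta(v)|^2\sum_{\sigma,\tau}[X]_\sigma[Y]_\tau\,a_{\sigma\tau}a_{\tau\sigma}\ \lesssim\ \varepsilon a_*+\varepsilon^2.\end{aligned}$$

First give $X$ the symbols $(1,0)$ and $Y$ the symbols $(0,1)$. Then $|a_{+-}|^2\lesssim\varepsilon a_*+\varepsilon^2$, which with (3.6) gives $a_*\lesssim\varepsilon$. Next take $Y=X$, to get $(\nabla_x-\nabla_y)a_{++}\lesssim\varepsilon^2$. Together with (3.6), this proves
$$a_{\sigma\tau}(x,x)\lesssim\varepsilon,\qquad(\nabla a_{++})(x,x)\lesssim\varepsilon^2.\tag{3.8}$$

**Step 7: conclusion.** By (3.8), $r\lesssim d\varepsilon$ within distance $d$ of the centre, as long as we stay in our square. This gives (c). For larger $d$, (c) is trivial.

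For a real local observable, put $X_x[r]=\sum\alpha_eK(e)r(b_e+x,w_e+x)$. Then
$$\mathbb E[X_x\mid\mathcal F]=2\operatorname{Re}\big(X_x[r_{++}]+X_x[r_{+-}]\big)+\text{negligible}.$$
The term $X_x[r_{+-}]$ is $e^{2ik_0x}$ times a polynomial $\lesssim\varepsilon$. Since $\hat\Phi$ has a double zero at $\pm2k_0$, filtering reduces it to $\lesssim\varepsilon^3$. By (3.5) and (3.8),
$$X_x[r_{++}]=[X]\,a^\circ(x)+(\text{a polynomial}\lesssim\varepsilon^2).\tag{3.9}$$
This proves (a).

The complex flow $K(e)r_{++}(b_e,w_e)$ has negligible divergence. So the discrete curl of $(X^1_x[r_{++}],X^2_x[r_{++}])$ is negligible. By (3.9) and (P1),
$$\omega_2\partial_1a^\circ-\omega_1\partial_2a^\circ\lesssim\varepsilon^3.$$
By the definition of $A$, the operator $\sum A_{ij}\omega_j\partial_i$ is a multiple of $\omega_2\partial_1-\omega_1\partial_2$. Differencing (3.9) for $X^j$ now gives $\mathsf L_x[r_{++}]\lesssim\varepsilon^3$, which proves (b). ∎

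**Lemma 6.** The limit $\kappa(x,z)=\lim_{z'\to\infty}\operatorname{Cov}(\mathsf L_x,h(z)-h(z'))$ exists, and
$$|\kappa(x,z)|\le C(1+|x-z|)^{-5/2},\qquad\sum_{x\in\Lambda}\kappa(x,z)=\frac1\pi.$$
The spectral measure $S$ of the stationary-increment field $\bar h|_\Lambda$ is finite away from $0$. Near $0$ it has density
$$\frac{\pi^{-1}+O(|k|^{1/3})}{4\pi^2A(k)}.\tag{3.10}$$

*Proof.* Let $z,z'$ be at distance comparable to $\ell$ from $x$. Proposition 5(b) with $L=\ell$, together with Lemma 3, bounds $\operatorname{Cov}(\mathsf L_x,h(z)-h(z'))$ by $C\ell^{-3}\log^C\ell$. Dyadic summation gives the existence and decay of $\kappa$.

For a smooth cutoff $\chi$, the linear statistic $\mathsf L(\chi(\cdot/N))$ has coefficients $O(1/N)$. Its covariance with $h(z)-h(0)$ is therefore $O(\log N/N)$. Hence $\kappa_0=\sum_x\kappa(x,z)$ is independent of $z$.

The Fourier multiplier of $\mathsf L$ is $A(k)(1+O(|k|))$. The Fourier transform of $\kappa(\cdot,0)$ is $\kappa_0+O(|k|^{1/3})$. Transforming the identity
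$$\operatorname{Cov}(\mathsf L_x,h(0)-h(y))=\kappa(x,0)-\kappa(x-y,0)$$
gives (3.10) with $\kappa_0$ in place of $\pi^{-1}$. Consequently $\operatorname{Var}(h(x)-h(0))=(\kappa_0/\pi)\log|x|+O(1)$, and (K4) identifies $\kappa_0$. ∎

## 4. Covariances with increasing functions

Let $\mathbb B=Q_{L^2}(0)$. Normalise the height to vanish at a fixed face just outside $\mathbb B$, and let $\tau$ denote the heights outside $\mathbb B$. *Increasing* means increasing in the heights in $\mathbb B$, for each fixed $\tau$. Put
$$g(x)=\exp\big(-\sqrt{1+|x|^2/L^2}\big).$$
Sums over $x\in\Lambda$ are restricted to $|x|\le L^2/2$. The resulting boundary terms are negligible.

Let $W_s(z)$, $z\in\mathbb B$, be independent Brownian motions, independent of $h$. Set $Y_s=s\bar h+W_s$, and let $\mathcal G_s$ be generated by $\tau$ and $(Y_{s'})_{s'\le s}$. Given $\mathcal G_s$, the law of $h$ is proportional to
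$$\mu(h\mid\tau)\exp\big(\langle Y_s,\bar h\rangle-s|\bar h|^2/2\big).$$

This is a product of one-site weights on a distributive lattice of height functions. So increasing functions are positively correlated, also after conditioning on some heights. Moreover, their conditional expectations increase with the conditioned heights [FKG, Ho].

Let $\mathcal U$ be the class of functions $U(\tau,y)$ with $|U|\le1$ that are increasing and smooth in $y\in\mathbb R^{\mathbb B}$, with bounded derivatives. We suppress $\tau$ and define
$$J(s)=\sup_{U\in\mathcal U}\sum_{z\in\mathbb B}g(z)\,\mathbb E\,\partial_zU(Y_s),\qquad I(s)=1+\int_0^sJ(s')\,ds'.$$
Gaussian integration by parts gives, for every $y$,
$$\mathbb E\,\partial_zU(y+W_s)\le s^{-1/2}.\tag{4.1}$$
In particular $J(s)\le CL^2s^{-1/2}$.

**Lemma 7.** The function $J$ is non-increasing. For $U\in\mathcal U$, $s\lesssim1$, neutral $X$ and $1\le\ell_1\le L$,
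$$\sum_xg(x)\,\big|\operatorname{Cov}(\tilde X_x,U(Y_s))\big|\lesssim I(s),\tag{4.2}$$
$$\sum_xg(x)\,\big|\operatorname{Cov}(\mathbb E[\mathsf L_x\mid\mathcal F_{x,\ell_1}],U(Y_s))\big|\lesssim I(s)/\ell_1.\tag{4.3}$$

*Proof.* For $s'<s$, put
$$V(y,h)=\mathbb E_W\,U\big(y+(s-s')\bar h+W_{s-s'}\big).$$
It is increasing in both arguments. We have $\mathbb E[U(Y_s)\mid\mathcal G_{s'}]=U_{s'}(Y_{s'})$ for a smooth function $U_{s'}$, and
$$\partial_zU_{s'}=\mathbb E[\partial_{y_z}V\mid\mathcal G_{s'}]+\operatorname{Cov}(V,h(z)\mid\mathcal G_{s'}).\tag{4.4}$$
Both terms are nonnegative. So $U_{s'}\in\mathcal U$ and $\mathbb E\partial_zU_{s'}(Y_{s'})\ge\mathbb E\partial_zU(Y_s)$. Thus $J$ is non-increasing.

Let $Q=Q_{2\ell}(x)$, $\mathcal F=\mathcal F_{x,2\ell}$ and $\mathcal G'_{s'}=\mathcal F\vee\mathcal G_{s'}$. Let $D_z$ be the right side of (4.4) with $\mathcal G'_{s'}$ in place of $\mathcal G_{s'}$. Then
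$$0\le D_z\le(s-s')^{-1/2}+CL^2.$$
The law of total covariance and FKG give $\mathbb ED_z\le\mathbb E\partial_zU_{s'}(Y_{s'})$.

For a bounded function $F$ of $h$, apply Itô's formula to the $\mathcal G'$-martingales generated by $F$ and $U(Y_s)$:
$$\mathbb E\operatorname{Cov}(F,U(Y_s)\mid\mathcal F)=\int_0^s\sum_{z\in Q}\mathbb E\big[\operatorname{Cov}(F,h(z)\mid\mathcal G'_{s'})\,D_z\big]\,ds'.$$
If $F\lesssim\ell^{-j}$ w.o.p., then by Lemma 3 so is the covariance inside the integral. Hence
$$\mathbb E\operatorname{Cov}(F,U(Y_s)\mid\mathcal F)\lesssim\ell^{-j}\int_0^s\sum_{z\in Q}\mathbb E\partial_zU_{s'}(Y_{s'})\,ds'+\text{negligible}.$$
For $\ell\le L$, the sum of the right side over $x$ with weights $g(x)$ is $\lesssim\ell^{2-j}I(s)$.

Now let $F_\ell$ be the conditional expectation, given $\mathcal F_{x,\ell}$, of $\tilde X_x$ or of $\mathsf L_x$. By Proposition 5 we may take $j=2$ or $j=3$, respectively. Iterate the identity
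$$\operatorname{Cov}(F_\ell,U)=\mathbb E\operatorname{Cov}(F_\ell,U\mid\mathcal F_{x,2\ell})+\operatorname{Cov}(F_{2\ell},U)$$
up to scale $L$. For (4.2) start from $\tilde X_x$ itself, and for (4.3) start from scale $\ell_1$. There are $O(\lambda)$ steps, and the last term contributes $\lesssim L^{2-j}$. ∎

The next lemma expresses the sum defining $J$ as a covariance with the Laplacian. This lets us bound $J$ in terms of itself.

**Lemma 8.** For every $n$ there is $s_0=\lambda^{-C(n)}$ with the following property. If $s\le s_0$, $U\in\mathcal U$, and $f:\mathbb R^2\to\mathbb R$ satisfies $|f|\le g$ and $|\nabla f|\le s_0g$, then
$$\Big|\operatorname{Cov}(\mathsf L(f),U(Y_s))-\frac s\pi\sum_{z\in\mathbb B}f(z)\,\mathbb E\partial_zU(Y_s)\Big|\le\lambda^{-n}I(s).\tag{4.5}$$
Moreover, $I(\lambda^2)\lesssim1$.

*Proof.* Let $d$ be a large power of $\lambda$, and put $\ell_1=d^{10}$ and $s_0=d^{-100}$. In the proof of (4.5), the exponents implicit in $\lesssim$ do not depend on $d$.

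Let $Q=Q_{\ell_1}(x)$ and $\mathcal F=\mathcal F_{x,\ell_1}$. Put $V(h)=\mathbb E_WU(s\bar h+W_s)$. By (4.3), we may replace each $\operatorname{Cov}(\mathsf L_x,U(Y_s))$ by $\mathbb E\operatorname{Cov}(\mathsf L_x,V\mid\mathcal F)$, at a total cost $\lesssim I(s)/\ell_1$.

*Linearising $V$.* The function $V$ is defined on real arrays. Its derivatives $v_z=\partial V/\partial h(z)$ lie in $[0,1]$, and $\mathbb Ev_z=s\,\mathbb E\partial_zU(Y_s)$.

Suppose $\delta=\sqrt s\,\|h-h''\|_2\le\lambda^{-2}$. The Gaussian density that shifts $h''$ to $h$ is $e^{\delta Z-\delta^2/2}$, with $Z$ standard normal, and
$$|e^{\delta Z-\delta^2/2}-1|\le C\delta\lambda^2+e^{-\lambda^2}(e^{2Z}+e^{-2Z}).$$
Weighting by $e^{\pm2Z}$ is, up to a constant, another Gaussian shift. Since $\partial_zU\ge0$, (4.1) therefore gives
$$|v_z(h)-v_z(h'')|\le C\delta\lambda^2v_z(h'')+Ce^{-\lambda^2}.$$

Take three copies $h,h',h''$ that are conditionally independent given $\mathcal F$. W.o.p. the segment from $h$ to $h'$ is within Euclidean distance $\lesssim\ell_1$ of $h''$. Write the conditional covariance using the pair $h,h'$, and integrate $\nabla V$ along this segment. Up to a negligible error,
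$$\mathbb E\operatorname{Cov}(\mathsf L_x,V\mid\mathcal F)-\sum_{z\in Q}\mathbb E\big[v_z\operatorname{Cov}(\mathsf L_x,h(z)\mid\mathcal F)\big]\lesssim\sqrt s\,\ell_1\sum_{z\in Q}\mathbb Ev_z.\tag{4.6}$$

*Replacing the conditional covariance by $\kappa$.* Condition first on the outside of a square around $x$ that just misses $z$. Proposition 5(b) gives, w.o.p.,
$$\operatorname{Cov}(\mathsf L_x,h(z)\mid\mathcal F)\lesssim(1+|x-z|)^{-3}.$$
If $|x-z|\le d$, choose $z'$ at distance about $d^2$ from $x$. Apply Proposition 5(c) along a path from $z$ to $z'$. With Lemma 6, this gives
$$\operatorname{Cov}(\mathsf L_x,h(z)\mid\mathcal F)-\kappa(x,z)\lesssim d^{-5}+d^4/\ell_1.$$
For $|x-z|>d$, the same difference is $\lesssim|x-z|^{-5/2}$. Since $\sum_x\kappa(x,z)=1/\pi$, we obtain w.o.p.
$$\sum_{x:\,z\in Q_{\ell_1}(x)}f(x)\operatorname{Cov}(\mathsf L_x,h(z)\mid\mathcal F_{x,\ell_1})-\frac{f(z)}\pi\lesssim d^{-1/2}g(z).$$

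Now multiply (4.6) by $f(x)$ and sum. Because $J$ is non-increasing, $\sum_zg(z)\mathbb Ev_z\le sJ(s)\le I(s)$. The total error is thus
$$\lesssim\big(\ell_1^{-1}+\sqrt s\,\ell_1^3+d^{-1/2}\big)I(s).$$
Taking $d$ large proves (4.5).

*Closing the estimate.* Take $n=2$ and $f=g$. The coefficients of the linear statistic $\mathsf L(g)$ have bounded $\ell^2$ norm. So $\operatorname{Cov}(\mathsf L(g),U)\lesssim1$ by Lemma 3.

Let $J_*=\sup_{s\le s_0}sJ(s)$, which is finite by (4.1). Using (4.1) on $[0,L^{-4}]$, we have $I(s_0)\le C+4\lambda J_*$. Then (4.5) gives
$$J_*/\pi\le\lambda^C+\lambda^{-2}(C+4\lambda J_*).$$
Hence $J_*\lesssim1$. Finally, $I(\lambda^2)\le I(s_0)+\lambda^2J(s_0)\lesssim1$. ∎

**Proposition 9.** Let $u$ be an increasing function of $h$ with $|u|\le1$. Let $f$ be supported in $\{|x|\le L\}$.

* **(a)** For neutral $X$,
$$\operatorname{Cov}\Big(\sum_xf(x)X_x,\,u\Big)\lesssim\|f\|_\infty+\|\nabla f\|_2,$$
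where the gradient and norms are discrete.
* **(b)** For every $n$ there is $C(n)$ such that, if $0\le f\le1$ and $|\nabla f|\le\lambda^{-C(n)}$ on $\mathbb R^2$, then
$$\operatorname{Cov}(\mathsf L(f),u)\ge-\lambda^{-n}.$$

*Proof.* Write $\mathbb E[u\mid\mathcal G_s]=U(Y_s)$. Then $\partial_zU=\operatorname{Cov}(u,h(z)\mid\mathcal G_s)\ge0$, so $U\in\mathcal U$.

(a) Take $s=\lambda^2$. Rounding $Y_s/s$ recovers $\bar h$ w.o.p., so $\mathbb E|U(Y_s)-u|$ is negligible. Now (4.2) and Lemma 8 prove the claim for $\tilde X$. The difference $\sum f(x)(X_x-\tilde X_x)$ is a linear statistic with coefficient norm $O(\|\nabla f\|_2)$, so Lemma 3 applies to it.

(b) Take $s=s_0$ from Lemma 8, for a sufficiently large exponent. We have
$$\operatorname{Cov}(\mathsf L(f),u)=\operatorname{Cov}(\mathsf L(f),U(Y_s))+\mathbb E\operatorname{Cov}(\mathsf L(f),u\mid\mathcal G_s).$$
The first term is at least $-\frac12\lambda^{-n}$ by (4.5). As a combination of heights, $\mathsf L(f)$ has coefficients $O(\|\nabla f\|_\infty)$. So the second term has modulus at most
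$$C\|\nabla f\|_\infty J(s_0)\lesssim\|\nabla f\|_\infty/s_0.\qquad∎$$

## 5. Proof of Theorem 1

From now on $s$ denotes the integer time of the shuffle.

### 5.1 Transport along the characteristic

Let $z_s=\mathbf e_1$ for even $s$ and $z_s=0$ for odd $s$. The faces in $z_s+\Lambda$ are not updated in the step $s\to s+1$. Put
$$c'_s=z_s-z_0-\nabla_\rho\mathbb E[h_s(z_s)-h_0(z_0)].$$
By Lemma 4, $c'_s=c_s+O(1)$.

For smooth compactly supported $f$, let $f^\circ(x)=\int_{[0,1]^2}f(x+y)\,dy$. The sum of $f^\circ$ over any translate of $\Lambda$ is $\int f$. Define
$$M_s(f)=\sum_{z\in z_s+\Lambda}f^\circ(z-c'_s)\,\bar h_s(z).$$

Call a variable $\Xi$ with $|\Xi|\le L^C$ *admissible at time $s$* if $\mathbb E[\Xi\mid h_s]-\mathbb E\Xi$ depends only on height differences, is increasing in the sense of Section 4, and is $\lesssim1$ w.o.p.

By (1.1), $\mathbb E[h_t(z)\mid h_s]$ is increasing in $h_s$, commutes with adding constants, and depends only on faces within distance $t-s$ of $z$. In particular it is 1-Lipschitz in the supremum norm. Lemma 3 therefore shows that, for $s\le t\le L$, a difference $H-H'$ is admissible whenever:

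* $H$ is a convex combination of time-$t$ heights within distance $L$ of the origin;
* $H'$ is either a time-$s$ height outside $\mathbb B$, or a convex combination of time-$t$ heights outside $Q_{2L^2}(0)$.

**Lemma 10.** Let $\Xi$ be admissible at time $s\ge1$, and let $f(\cdot-c'_s)$ be supported in $\{|x|\le L/2\}$. Then
$$\operatorname{Cov}\big(M_s(f)-M_{s-1}(f),\,\Xi\big)\lesssim\|f\|_\infty+\|\nabla f\|_2+\|\nabla^2f\|_1.$$

*Proof.* Put $F(x)=f^\circ(x+z_s-c'_s)$ and $a=(z_s-c'_s)-(z_{s-1}-c'_{s-1})$. By Lemma 4, the observable
$$X=\bar h_s(z_s)-\bar h_s(z_{s-1})-\sum_ja_j\big(\bar h_s(z_{s-1}+\gamma_j)-\bar h_s(z_{s-1})\big)$$
is neutral. Since $h_{s-1}=h_s$ on $z_{s-1}+\Lambda$, summation by parts gives
$$M_s(f)-M_{s-1}(f)=\sum_xF(x)X_x+\sum_xG(x)\,\bar h_s(z_{s-1}+x),$$
where
$$G(x)=F(x)-F(x-a)-\sum_ja_j\big(F(x)-F(x-\gamma_j)\big).$$

The function $G$ has sum zero and $\|G\|_1\le C\|\nabla^2f\|_1$, so (2.1) handles the second sum. For the first, truncate $\mathbb E[\Xi\mid h_s]-\mathbb E\Xi$ at $\pm\lambda^C$. This preserves monotonicity and costs a negligible error. Then apply Proposition 9(a). ∎

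*Proof of part 1.* By periodicity, assume that $y$ is bounded. Take $L=C(t+R)$ and $M_s=M_s(\theta_R(\cdot-y))$. Then
$$\operatorname{Var}(M_t-M_0)=\sum_{s=1}^t\operatorname{Cov}\big(M_s-M_{s-1},\;2M_t-M_s-M_{s-1}\big).$$
Each of $M_t$, $M_s$ and $M_{s-1}$ becomes admissible at time $s$ after subtracting the same time-$s$ height outside $\mathbb B$. By Lemma 10, every summand is $\lesssim R^{-2}$.

Finally, $M_s-\bar h_s^R(y+c_s)$ is the sum of two terms. One is a linear statistic with coefficient norm $O(1/R)$. The other is a zero-sum combination of heights with $\ell^1$ norm $O(1/R)$. By Lemma 3, both have $L^2$ norm $\lesssim1/R$. ∎

### 5.2 The variance

*Proof of part 2.* We may assume that $t$ is large. Put $L=t^3$. Let $\|\cdot\|$ be the norm dual to $\sqrt A$, and let $\Gamma=-\frac1{2\pi}\log\|\cdot\|$. Then $-A(\nabla)\Gamma=\delta_0$.

Choose $\theta$ radial for this norm, positive in the open unit ball and zero outside it. Set
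$$R_0=\lambda^{C_0},\qquad R_2=\sqrt t\,\lambda^{C_0},$$
where the constant $C_0$ is sufficiently large. Below, *small* means at most $\lambda^{-n}$, where $n$ can be made as large as needed by increasing $C_0$.

Let $\xi,\xi'$ each be a difference of two translated bumps $\theta_R$, with possibly different $R\ge R_0$. Integrating (3.10) gives, at any single time,
$$\operatorname{Cov}\Big(\int\xi h_s,\int\xi'h_s\Big)=\frac1\pi\iint\xi(x)\Gamma(x-y)\xi'(y)\,dx\,dy+\text{small}.\tag{5.1}$$
Indeed, the error term in (3.10) contributes $O(R_0^{-1/3})$, and discretisation contributes $\lesssim1/R_0$.

**Removing the smallest scales.** The field $Z(x)=\bar h_t(z+x)-\bar h_0(x)$, $x\in\Lambda$, is stationary. Taking increments shows that, on $k\ne0$, its spectral measure $\nu$ is at most $3(S_0+S_t)$ plus a measure of bounded mass. Hence
$$0\le\operatorname{Var}Z(0)-\operatorname{Var}\sum_x\theta_{R_0}^\circ(x)Z(x)\le C\int\min(1,R_0^2|k|^2)\,d\nu=O(\log R_0).$$
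With $\alpha=h_t^{R_0}(z)$ and $\beta=h_0^{R_0}(0)$, it follows that
$$V_t(z)=\operatorname{Var}(\alpha-\beta)+O(\log\log t).$$
Here and below, errors that are small in $L^2$ can be discarded. This is because all the variances involved are $\lesssim1$, by part 1 and Lemma 3.

**Reduction to one covariance.** Fix $y_0$ with $|y_0|=4L^2$. Put $o=h_t^{R_2}(y_0)$ and $\beta'=h_0^{R_2}(0)$, and define
$$\Theta(R,R')=\operatorname{Cov}\big(\alpha-o,\;h_0^R(0)-h_0^{R'}(0)\big).$$
Then
$$\begin{aligned}\operatorname{Var}(\alpha-\beta)={}&\operatorname{Var}(\alpha-\beta')+\operatorname{Var}(\beta-\beta')\\&+2\operatorname{Cov}(\beta'-o,\beta-\beta')-2\Theta(R_0,R_2).\end{aligned}$$

By part 1, we may replace $\beta'$ by $h_t^{R_2}(c_t)$ in the first term, and $o$ by $h_0^{R_2}(y_0-c_t)$ in the third. Write $d=|z-c_t|$. By (5.1), the first three terms are, up to $O(1)$,
$$\frac1{2\pi^2}\log\frac{(d+R_2)^2}{R_0R_2},\qquad\frac1{2\pi^2}\log\frac{R_2}{R_0},\qquad0.$$
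Therefore
$$V_t(z)=\frac1{\pi^2}\log(d+\sqrt t)-2\Theta(R_0,R_2)+O(\log\log t).\tag{5.2}$$

**Bounds on $\Theta$.** For $R_0\le R<R'\le4R_2$, let $f_{R,R'}=\Gamma*(\theta_R-\theta_{R'})$. By Newton's theorem, it is nonnegative and supported in $\{\|x\|\le R'\}$. It also satisfies
$$f_{R,R'}\le C\lambda,\qquad|\nabla^jf_{R,R'}(x)|\le C_j(R+|x|)^{-j}\quad(j\ge1).\tag{5.3}$$
By Taylor expansion and Lemma 3, $\mathsf L(f_{R,R'})$ at time $0$ differs from $\bar h_0^R(0)-\bar h_0^{R'}(0)$ by $\lesssim1/R$ in $L^2$.

By scaling, $f_{2R_2,4R_2}$ is bounded below by a positive constant on $\{\|x\|\le R_2\}$. So both $f_{R_0,R_2}$ and $C\lambda f_{2R_2,4R_2}-f_{R_0,R_2}$ are nonnegative. The variable $\alpha-o$ is admissible at time $0$. Proposition 9(b), applied to these two functions after normalisation, gives
$$-1\le\Theta(R_0,R_2)\le C\lambda\,\Theta(2R_2,4R_2)+1.\tag{5.4}$$
The left inequality and (5.2) prove the upper bound on $V_t(z)$.

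Now suppose $\|z-c_t\|\ge5R_2$. In $\Theta(2R_2,4R_2)$, move both time-$0$ averages to time $t$ by part 1, and apply (5.1). The integral vanishes, because $f_{2R_2,4R_2}(\cdot-c_t)$ is zero on the bumps defining $\alpha$ and $o$. So $\Theta(2R_2,4R_2)$ is small. Then (5.4) and (5.2) give (1.2). ∎

### 5.3 The lower bound for uniform weights

*Proof of part 3.* Keep the notation above, and put $R_1=\sqrt t/\log t$. Cauchy–Schwarz for the cross-spectral measure of $h_0$ and $h_t$, together with (3.10), gives
$$|\Theta(R_1,R_2)|\le C+C\int|\hat\theta(R_1k)-\hat\theta(R_2k)|\,\frac{dk}{|k|^2}=O(\log\log t).$$
By (5.2), it remains to prove $\Theta(R_0,R_1)\le C$, uniformly in $z$, for all but the exceptional times.

**An algebraic identity.** For uniform weights, the law of the height differences is invariant under $(z,s)\mapsto(z+\mathbf e_1,s+1)$. Hence $c'_s=cs$.

Consider a face that has just been updated. The differences between its height and those of its four neighbours have means $v\pm\rho_j$. By Lemma 4, their symbols are $\omega(-c\pm\mathbf e_j)$.

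The product of the two symbols with $j=1$ and the product of the two with $j=2$ contain the same four vertex factors $\phi,\psi$. By the Kasteleyn sign condition, these products are opposite. Thus
$$2\omega(c)^2=\omega(\mathbf e_1)^2+\omega(\mathbf e_2)^2.$$
So the nonzero real quadratic form
$$A'(k)=\tfrac12\sum_j(\mathbf e_j\cdot k)^2-(c\cdot k)^2$$
vanishes at the complex covector $\omega$, as $A$ does. It is therefore a nonzero multiple of $A$.

**A wave equation.** We use an identity analogous to the four-point relation of [BG]. Let the face $y$ be updated in the step $s\to s+1$. Given the other heights, $h_s(y)$ is uniform on the set
$$\{\max_\pm h_s(y\pm\mathbf e_1)-\tfrac14,\ \min_\pm h_s(y\pm\mathbf e_2)+\tfrac14\}.$$
Let $\xi_s^-(y)$ be its deviation from this conditional mean, and let $\xi_s^+(y)=h_{s+1}(y)-\mathbb E[h_{s+1}(y)\mid h_s]$.

For $s\ge1$ we have $h_s(y)=h_{s-1}(y)$. Adding the two conditional means, with $p_s=\frac12$ in (1.1), gives
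$$\bar h_{s+1}(y)+\bar h_{s-1}(y)-\frac12\sum_{j,\pm}\bar h_s(y\pm\mathbf e_j)=\xi_s^+(y)+\xi_s^-(y).\tag{5.5}$$

Let $f=f_{R_0,R_1}$. Multiply (5.5) by $f^\circ(y-cs)$ and sum over $y$. With $\Delta=\sum_j(\mathbf e_j\cdot\nabla)^2$, Taylor expansion turns the left side into
$$\begin{aligned}&[M_{s+1}-2M_s+M_{s-1}](f)+[M_{s+1}-M_{s-1}](c\cdot\nabla f)\\&\qquad+\tfrac12[M_{s+1}+M_{s-1}]\big((c\cdot\nabla)^2f\big)-\tfrac12M_s(\Delta f).\end{aligned}$$
By (2.1) and (5.3), the remainder is $\lesssim1/R_0$ in $L^2$.

Average over $1\le s\le T=\lfloor R_0\rfloor$ and take the covariance with $\alpha-o$. Lemma 10 and (5.3) give three estimates.

* The first term telescopes and contributes $\lesssim1/T$.
* The second term contributes $\lesssim1/R_0$.
* In the last two terms, each $M_{s'}$ can be replaced by $M_0$ at a cost $\lesssim T/R_0^2$.

What remains is the covariance of $\alpha-o$ with $M_0(-A'(\nabla)f)$. Up to a small error, this is a fixed nonzero multiple of $\Theta(R_0,R_1)$.

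**The noise terms.** The variable $\xi_s^-(y)$ is uncorrelated with $\alpha-o$, because (1.1) overwrites $h_s(y)$ without using it. The variables $\xi_s^+(y)$ are bounded and, given the past, independent and centred. Put
$$\delta_n=\max_y\big\|\mathbb E[h_n(y)\mid h_1]-\mathbb E[h_n(y)\mid h_0]\big\|_{L^2}.$$
The martingale increment of $\alpha-o$ in the step $s\to s+1$ has $L^2$ norm at most $2\delta_{t-s}$. Since $\|f\|_2\le CR_1$, Cauchy–Schwarz gives
$$|\Theta(R_0,R_1)|\le1+CR_1\Big(\frac1T\sum_{s=1}^T\delta_{t-s}^2\Big)^{1/2}.\tag{5.6}$$

By orthogonality of martingale increments and part 2,
$$\sum_{n\le N}\delta_n^2\le V_N(0)+V_N(\mathbf e_1)\le C\log N.$$
Hence the averages in (5.6) sum to $O(\log N)$ over $t\in[N,2N]$. They can exceed $R_1^{-2}=\log^2t/t$ for only $O(N/\log N)$ of these times. At all other times, $|\Theta(R_0,R_1)|\le C$ for every $|z|\le t^2$. Summing over dyadic ranges completes the proof. ∎
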